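\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\vep}{\varepsilon}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\loc}{\operatorname{loc}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Partial Regularity for the Richards Equation]{Partial Regularity of the Free Boundary for the Richards Equation in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the interface between the saturated and unsaturated parts of a porous medium, for the elliptic-parabolic equation $\partial_t c(u)-\Delta u=\dive k(u)$ in any dimension $n\geq2$. Here $k$ is Lipschitz, and $c$ lies in a class containing $(u^+)^m$ for all $m>2$. For every bounded weak solution of bounded variation in time, we prove that at almost every time either the solution vanishes identically, or the free boundary is a $C^{1,\alpha}$ hypersurface outside a closed set of dimension at most $n-2$. This bound is optimal. We assume no flatness, monotonicity or genericity, and the boundary data may jump. In the van Genuchten--Mualem model with gravity, the result holds for all exponents $m>2$ and fails for $1<m<2$. For $\partial_t(u^+)^m=\Delta u$ with $m>2$ and $n\leq3$, we also show that generic boundary data produce no singular points at almost every time.
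\end{abstract}

\maketitle

\section{Introduction}

After the Kirchhoff transform, the Richards equation for water in a homogeneous soil takes the form
\begin{equation}\label{eq:main}
\partial_t c(u)-\Delta u=\dive k(u)\quad\text{in } Q:=\Omega\times(0,T),
\end{equation}
where $\Omega\subset\R^n$ is open and connected. The unknown $u$ is a suction potential, $c(u)$ is the moisture deficit, and $k:\R\to\R^n$ accounts for gravity. Both $c$ and $k$ vanish on $(-\infty,0]$. Thus $u$ is harmonic in the saturated region $\{u<0\}$, and it solves a parabolic equation in the unsaturated region $\{u>0\}$. The free boundary $\{u=0\}$ is the water table.

The standard constitutive laws are those of van Genuchten and Mualem \cite{vG}. In terms of the suction head $h$ and an exponent $m>1$, they read
\begin{equation}\label{eq:vG}
\begin{gathered}
S=\big(1+(h^+)^m\big)^{-\frac{m-1}{m}},\qquad \mathsf K=S^{1/2}\big(1-(h^+)^{m-1}S\big)^2,\\
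u=\int_0^h\mathsf K,\qquad c(u)=1-S,\qquad k(u)=(1-\mathsf K)e_n.
\end{gathered}
\end{equation}
Near $u=0$, the function $c(u)$ is comparable to $(u^+)^m$, and $|k(u)|$ is comparable to $(u^+)^{m-1}$.

\subsection{A brief history}
In one dimension, van Duyn and Peletier \cite{vDP,vD} constructed weak solutions and proved that the interface is continuous. Bertsch and Hulshof \cite{BH} obtained classical solutions when $c$ is convex near $0$ and $c'(0)=0$. In any dimension, well-posedness goes back to Alt and Luckhaus \cite{AL} and Otto \cite{O}, and Kim and Po\v{z}\'ar \cite{KP} developed a viscosity theory. DiBenedetto and Gariepy \cite{DG} showed that $c(u)$ is continuous. For monotone flows, Hulshof and Wolanski \cite{HW} proved Lipschitz continuity of the interface.

Recently, Kriventsov and Soria-Carro \cite{KS} found the optimal regularity of the interface for $n=1$, $c(u)=u^+$, $k=0$, and bounded data. They asked to what extent elliptic-parabolic free boundaries regularize locally in higher dimensions, in the worst case and generically, given that the saturated phase may jump in time. They also pointed out that no local regularity theorem for the interface was available. For the related problem with two uniformly parabolic phases, they had shown that flat free boundaries are smooth \cite{KS2}.

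In this paper, we answer the worst-case question for a class of equations with $c'(0)=0$, which contains \eqref{eq:vG} for $m>2$. We answer the generic question for the corresponding power laws in the physical dimensions.

\subsection{Challenges}
A theorem on flat free boundaries gives no bound for the set of non-flat points. To treat an arbitrary solution, one must first exclude that $u$ vanishes to infinite order, or on an open set. This is a question of unique continuation. The usual frequency formulas and Carleman estimates for parabolic equations do not apply, because the coefficient $c'(u)$ of $\partial_tu$ degenerates on the very set under study.

One may instead fix $t$ and write, formally,
\begin{equation}\label{eq:schr}
\Delta u+\dive k(u)=Vu,\qquad V=\frac{c'(u)}{u}\,\partial_tu.
\end{equation}
However, $\partial_tu$ need not be a function. The potential $u$ jumps when the boundary data jump, and it can also jump when an unsaturated region disappears; see \cite[Figure~1]{KS}. The natural estimate only makes $\partial_tu$ a measure, and unique continuation fails already for $V\in L^1$ \cite{KN}. We need much more integrability, and we need it on an \emph{open} set whose complement is too small to disconnect $\Omega$.

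\subsection{Assumptions and main results}
Let $n\geq2$. Our hypotheses are:
\begin{enumerate}
\item[$(H_1)$] $c\in C^1(\R)$ is nondecreasing, $c'(0)=0$, and $(c')^{\sigma_0}$ is locally Lipschitz for some $0<\sigma_0<1$;
\item[$(H_2)$] $k:\R\to\R^n$ is locally Lipschitz;
\item[$(H_3)$] $\partial_tu$ is a finite measure on $Q$.
\end{enumerate}
Weak solutions are bounded by definition (see Section~\ref{sec:weak}), so only the values of $c$ and $k$ on a compact interval matter. If $m>2$, then $(H_1)$ holds with $\sigma_0=1/(m-1)$ for $c(u)=(u^+)^m$, and both $(H_1)$ and $(H_2)$ hold for \eqref{eq:vG} with bounded suction. We do not require $c$ to vanish on $(-\infty,0]$, so sign-changing solutions of the fast diffusion equation $\partial_t(|u|^{m-1}u)=\Delta u$, $m>2$, are covered too. Condition $(H_3)$ allows $u$ to jump at a dense set of times.

\begin{thm}\label{thm:main}
Let $u$ be a weak solution to \eqref{eq:main} under $(H_1)-(H_3)$, and let $0<\alpha<1$. For almost every $t\in(0,T)$, either $u(\cdot,t)\equiv0$, or there is a relatively closed set $\B_t\subset\Omega$ with $\h^{n-2}(\B_t)<\infty$ and the following properties:
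\begin{enumerate}[$(i)$]
\item (Regularity of $u$). $u(\cdot,t)\in C^{1,\alpha}_{\loc}(\Omega\setminus\B_t)$.
\item (Unique continuation). $u(\cdot,t)$ has no zero of infinite order in $\Omega\setminus\B_t$.
\item (Regularity of the free boundary). The sets
$$
\Gamma_t:=\{x\in\Omega\setminus\B_t:u(x,t)=0\},\qquad \mathcal S_t:=\{x\in\Gamma_t:\nabla u(x,t)=0\}
$$
have locally finite $\h^{n-1}$ and $\h^{n-2}$ measure in $\Omega\setminus\B_t$, respectively. Hence the singular set $\Sigma_t:=\B_t\cup\mathcal S_t$ is closed in $\Omega$, and
$$
\dim_{\h}\Sigma_t\leq n-2.
$$
Outside $\Sigma_t$, the free boundary is a $C^{1,\alpha}$ hypersurface on which $\nabla u\neq0$. It is $C^{2,\alpha}$ if $k=0$.
\end{enumerate}
\end{thm}

The theorem is local, and we know of no earlier partial regularity result for these free boundaries. The dimension $n-2$ cannot be lowered, and for the laws \eqref{eq:vG} with $1<m<2$ the zero set can have interior (Theorem~\ref{thm:optimal}).

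Condition $(H_3)$ follows from mild assumptions on the data
\begin{equation}\label{eq:data}
u=g\ \text{ on }\partial\Omega\times(0,T),\qquad c(u(\cdot,0))=v_0\ \text{ in }\Omega.
\end{equation}

\begin{cor}[Discontinuous data]\label{cor:data}
Let $\Omega$ be bounded and smooth, and let $g\in BV(0,T;L^1(\partial\Omega))$. Suppose that either
\begin{enumerate}[$(a)$]
\item $(H_1)$ and $(H_2)$ hold, and $v_0=c(u_{\rm in})$ with $u_{\rm in}\in C^2(\overline\Omega)$; or
\item $c(u)=(u^+)^m$ with $m>2$, $k=0$, and $v_0$ is merely bounded.
\end{enumerate}
Then every weak solution to \eqref{eq:main}, \eqref{eq:data} satisfies the conclusion of Theorem~\ref{thm:main}.
\end{cor}

In the physical dimensions, almost every constant shift of the boundary data removes the singular set.

\begin{thm}[Generic regularity]\label{thm:generic}
Let $n\in\{2,3\}$, $c(u)=(u^+)^m$ with $m>2$, and $k=0$. Let $\Omega$ be bounded and smooth, $g\in C^\infty(\overline Q)$, and $0\leq v_0\in L^\infty(\Omega)$. Denote by $u^\lambda$ the weak solution with data $g+\lambda$ and $v_0$. Then, for almost every $\lambda\in\R$ and almost every $t\in(0,T)$, we have $u^\lambda(\cdot,t)\in C^1(\Omega)$ and
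$$
\nabla u^\lambda(\cdot,t)\neq0\quad\text{on }\{u^\lambda(\cdot,t)=0\}.
$$
This set, if nonempty, is a $C^{2,\alpha}$ hypersurface for every $\alpha<1$.
\end{thm}

Our results do not cover the model $c(u)=u^+$ of \cite{KS}, the powers $1<m\leq2$, or lateral data that are only bounded.

\subsection{Ideas and methods}
We prove that $V$ in \eqref{eq:schr} belongs to $L^p$, with $p>n$, near every point outside $\B_t$. The rest of Theorem~\ref{thm:main} then follows from known results on elliptic equations. The role of $(H_1)$ can be seen from scaling. For $c(u)=(u^+)^m$, an unsaturated region of width $R$ and amplitude $a$ relaxes in a time of order $R^2a^{m-1}$. If $m>2$, a function that is Lipschitz in time changes by much less than $a$ during this period. So the solution should be nearly stationary wherever it is small.

The main step is an $\vep$-regularity theorem (Theorem~\ref{thm:eps}). As in the work of Caffarelli, Kohn, and Nirenberg \cite{CKN}, a covering argument then bounds the set where its hypothesis fails. We start from Kato's inequality, which says that $|\partial_tu|$ is a subsolution of the linearized equation. We test it against a solution of the adjoint equation, with the coefficient $c'(u)$ frozen at the final time. Since unique continuation is not yet known, we have no doubling property for this coefficient. The linear estimates must therefore hold for an \emph{arbitrary} nonnegative coefficient, and we obtain them from a resolvent bound in a sector (Lemmas~\ref{lem:res} and \ref{lem:test}). They lose a logarithm of the time scale, while $(H_1)$ gains a power. The same gain pays for localizing to a shrinking sequence of balls. As a result, smallness at one spatial scale gives regularity in a whole ball.

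For Theorem~\ref{thm:generic}, averaging in $\lambda$ improves the integrability of $\partial_tc'(u)$ enough to make $\B_t$ empty. A Sard-type argument then removes $\mathcal S_t$. This use of an ordered family of solutions is inspired by Figalli, Ros-Oton, and Serra \cite{FRS}.

\medskip
Section~\ref{sec:weak} contains Kato's inequality and the verification of $(H_3)$. The linear estimates are in Section~\ref{sec:tools}, and the $\vep$-regularity theorem is in Section~\ref{sec:eps}. We prove Theorem~\ref{thm:main} and its optimality in Section~\ref{sec:fb}, and Theorem~\ref{thm:generic} in Section~\ref{sec:generic}.

\section{Weak theory for data with jumps}\label{sec:weak}

From now on, $(H_1)$ and $(H_2)$ are in force.

\begin{defn}[Weak solution]
A weak solution to \eqref{eq:main} is a function $u\in L^\infty(Q)$ with $\nabla u\in L^2_{\loc}(Q)$ that satisfies the equation in distributions. It takes the data \eqref{eq:data} if $u\in L^2(0,T;H^1(\Omega))$ has trace $g$, and $c(u(\cdot,t))\to v_0$ in $L^1(\Omega)$ as $t\to0$ outside a null set.
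\end{defn}

\subsection{Kato's inequality}
The next lemma is a local form of the $L^1$ contraction principle of Otto \cite{O}. We recall his argument.

\begin{lem}\label{lem:kato}
Let $u$ be a weak solution to \eqref{eq:main}, and let $v$ be a weak solution with an extra source $F\in L^\infty(Q)$. Let $L$ be a Lipschitz constant for $k$ on their ranges. Then, for a vector field $b$ with $|b|\leq L$,
$$
\partial_t|c(u)-c(v)|\leq\Delta|u-v|+\dive(b\,|u-v|)+|F|\quad\text{in }\mathcal D'(Q).
$$
\end{lem}

\begin{proof}
Write $\mathcal A(u)=\nabla u+k(u)$. For $\vep>0$, let
$$
H(y)=\max\{-1,\min\{1,y/\vep\}\},\qquad G(y,l)=\int_l^yH(\xi-l)c'(\xi)\,d\xi.
$$
Let $l\in H^1_{\loc}(\Omega)\cap L^\infty(\Omega)$ be independent of time. Since $H$ is nondecreasing,
\begin{align*}
G(u(t),l)-G(u(t-h),l)&\leq H(u(t)-l)\big(c(u(t))-c(u(t-h))\big)\\
&=H(u(t)-l)\,\dive\int_{t-h}^t\mathcal A(u).
\end{align*}
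Dividing by $h$ and letting $h\to0$ gives
$$
\partial_tG(u,l)\leq\dive\big(H(u-l)\mathcal A(u)\big)-H'(u-l)\nabla(u-l)\cdot\mathcal A(u).
$$
The same holds for $v$, with $|F|$ added on the right. Regard $u=u(x,t)$ and $v=v(x,t')$ as functions of two different times. Take $l=v(\cdot,t')$ in the first inequality and $l=u(\cdot,t)$ in the second, and add. With $z=u-v$, we get
\begin{align*}
\partial_tG(u,v)+\partial_{t'}G(v,u)\leq{}&\dive\big(H(z)(\nabla z+k(u)-k(v))\big)\\
&-H'(z)\nabla z\cdot(\nabla z+k(u)-k(v))+|F|.
\end{align*}
The term with $H'$ is at most $L^2z^2H'(z)/4\leq L^2\vep/4$. As $\vep\to0$, both $G(u,v)$ and $G(v,u)$ tend to $|c(u)-c(v)|$. Finally, test with $\varphi(x,\frac{t+t'}2)\varrho(t-t')$ and let $\varrho$ tend to the Dirac mass. This gives the claim with $b=(k(u)-k(v))/(u-v)$ on $\{u\neq v\}$.
\end{proof}

\subsection{Bounded variation in time}
Corollary~\ref{cor:data} is a consequence of Theorem~\ref{thm:main} and the following lemma.

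\begin{lem}
In the setting of Corollary~\ref{cor:data}, $\partial_tu$ is a finite measure on $\Omega\times(t_1,T)$ for every $t_1>0$.
\end{lem}

\begin{proof}
Let $0\leq\zeta\in C^2(\overline\Omega)$ solve $-\Delta\zeta=1+L|\nabla\zeta|$ with $\zeta=0$ on $\partial\Omega$. If $u,v\in L^2(0,T;H^1(\Omega))$, we may test Lemma~\ref{lem:kato} with $\zeta$. An integration by parts yields
\begin{equation}\label{eq:L1}
\frac d{dt}\int_\Omega\zeta|c(u)-c(v)|+\int_\Omega|u-v|\leq C\int_{\partial\Omega}|u-v|+C\|F\|_\infty.
\end{equation}

In case $(a)$, the choice $v=u_{\rm in}$ gives $\int\zeta|c(u(t))-v_0|\leq Ct$. Next take $v(t)=u(t+h)$. The first integral in \eqref{eq:L1} is then at most $Ch$ for $t<h$. Since $g$ has bounded variation, we obtain
$$
\int_0^{T-h}\|u(t+h)-u(t)\|_{L^1(\Omega)}\,dt\leq Ch.
$$

In case $(b)$, we use the scaling argument of B\'enilan and Crandall \cite{BC}. For $1/2<\mu<1$, the function $v(x,t)=\mu^{-1/(m-1)}u(x,\mu t)$ is a solution. Its data differ from those of $u$ by $O(1-\mu)$ in $L^1$. By \eqref{eq:L1}, $\|u(x,t)-u(x,\mu t)\|_{L^1(Q)}\leq C(1-\mu)$, so $t\,\partial_tu$ is a finite measure.
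\end{proof}

\section{Some linear tools}\label{sec:tools}

\subsection{Notation}\label{sec:notation}
Fix $r>n/2$, and choose $\chi>1$ with $\frac1r<1-\frac1\chi<\frac2n$. Then $H^1_0(B_1)\subset L^{2\chi}(B_1)$. Let $p$ be any number large enough that
\begin{equation}\label{eq:p}
p\geq\max\{3r,4n\},\qquad\frac1p+\frac1\chi\leq1-\frac1r,\qquad1-\frac1p\geq\sigma_0.
\end{equation}
A prime on an exponent denotes the conjugate exponent. We set
$$
q=p',\qquad\delta=\frac1{3p},\qquad\sigma=1-3\delta,\qquad\tau=1-2\delta,\qquad\beta=1-\delta.
$$

In this section and the next, $u$ is a weak solution in $B_2\times(-2,0)$ and $\partial_tu$ is a finite measure. Let $L$ bound $c'$ and the Lipschitz constants of $c'$, $(c')^\sigma$, and $k$ on $[-\|u\|_\infty,\|u\|_\infty]$. Constants depending only on $n,r,\chi,p,L$ are called universal.

For a.e.~$x$, the function $u(x,\cdot)$ has bounded variation. We always use its left-continuous representative, and we write
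$$
u_0(x):=u(x,0^-),\qquad a_0(x):=c'(u_0(x)).
$$
Let $U(x,s)$ be the variation of $u(x,\cdot)$ on $(-s,0)$. By the slicing theorem \cite[Theorem~3.103]{AFP},
$$
\int_EU(x,s)\,dx=|\partial_tu|\big(E\times(-s,0)\big)\quad\text{for open }E\subset B_2.
$$

We use the backward time $s=-t$. For small $\vep>0$, let
$$
w^\vep(x,s):=\vep^{-1}|u(x,-s)-u(x,-s-\vep)|.
$$
Let $a^\vep(x,s)$ be the average of $c'$ between these two values of $u$. For a.e.~$x$,
\begin{equation}\label{eq:wU}
\int_0^sw^\vep\leq U(x,s+\vep),\qquad\liminf_{\vep\to0}\int_0^sw^\vep\geq U(x,s).
\end{equation}
Lemma~\ref{lem:kato} gives
\begin{equation}\label{eq:sub}
\iint w^\vep\big(a^\vep\varphi_s-\Delta\varphi-L|\nabla\varphi|\big)\,dxds\leq0
\end{equation}
for every $\varphi\geq0$ of class $C^1_sH^2_x$ with compact support in $B_2\times[0,2-\vep)$. Here $\varphi$ need not vanish at $s=0$. Indeed, multiplying it by an increasing cut-off in $s$ only adds a nonnegative term on the left.

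\subsection{A bound for the variation}

\begin{lem}\label{lem:bounded}
There is a universal $C$ such that
$$\|U(\cdot,1)\|_{L^\infty(B_1)}\leq C\|U(\cdot,2)\|_{L^1(B_2)}.$$
\end{lem}

\begin{proof}
Let $1\leq\rho<\rho'\leq2$, and let $f\geq0$ be bounded and supported in $B_\rho$. The solution of $-\Delta\phi=f$ in $H^1_0(B_2)$ satisfies $\phi\geq0$ and $\phi+|\nabla\phi|\leq C|x|^{1-n}*f$. Test \eqref{eq:sub} with $\phi$ times a cut-off that equals $1$ on $B_\rho\times[0,\rho]$ and has compact support in $B_{\rho'}\times[0,\rho')$. By \eqref{eq:wU} and Fatou's lemma,
$$
\int fU(\cdot,\rho)\leq C(\rho'-\rho)^{-2}\int_{B_{\rho'}}\big(|x|^{1-n}*f\big)U(\cdot,\rho').
$$
Since $f$ is arbitrary,
$$
U(x,\rho)\leq C(\rho'-\rho)^{-2}\int_{B_{\rho'}}|x-y|^{1-n}U(y,\rho')\,dy\quad\text{for a.e. }x\in B_\rho.
$$
The kernel lies in $L^{(n+1)/n}_{\loc}$. Hence $n+1$ applications of Young's inequality, with $\rho'-\rho=1/(n+1)$, lead from $L^1$ to $L^\infty$.
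\end{proof}

\subsection{The frozen equation}
In the next two lemmas, $a_0$ can be any bounded nonnegative function on $B_1$, and the constants do not depend on it. We take $\theta\in\{0,1/p\}$, with the convention $a_0^0=1$.

For $z\in\mathbb C\setminus(-\infty,0]$, let $G_z$ be the inverse of $za_0-\Delta$ on $H^1_0(B_1;\mathbb C)$. It exists because the associated form becomes coercive after multiplication by $e^{-i(\arg z)/2}$. For the same reason, the holomorphic family $G_z:L^2\to H^1_0$ is bounded on each sector $|\arg z|\leq\omega<\pi$. The following proof adapts the classical $L^q$ estimate of the numerical range of an elliptic operator; see \cite[Section~7.3]{P}.

\begin{lem}[Resolvent estimate]\label{lem:res}
There are universal $\omega\in(\pi/2,\pi)$ and $C$ such that, for $f\in L^\infty(B_1)$ and $|\arg z|\leq\omega$, the function $\psi=G_z(a_0^\theta f)$ satisfies
$$
\big\||\psi|+|\nabla\psi|\big\|_{(2r)'}+\big\|(1+|z|a_0)^{1/p}\psi\big\|_{r'}\leq C|z|^{-\theta}\|f\|_q.
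$$
\end{lem}

\begin{proof}
Note that $1<q<2$. Let $\langle\psi\rangle=(|\psi|^2+\vep^2)^{1/2}$, and set
$$
I=\int\langle\psi\rangle^{q-2}|\nabla\psi|^2,\qquad J=\int a_0|\psi|^2\langle\psi\rangle^{q-2},\qquad D=\int\nabla\psi\cdot\nabla\big(\bar\psi\langle\psi\rangle^{q-2}\big).
$$
Since $|\nabla\langle\psi\rangle|\leq|\nabla\psi|$, we have $|D-I|\leq(2-q)I$. Thus $|D|\geq(q-1)I$ and $|\arg D|\leq\arcsin(2-q)$. Choose $\omega>\pi/2$ with $\omega+\arcsin(2-q)<\pi$. Then the angle between $zJ$ and $D$ stays away from $\pi$. Testing the equation with $\bar\psi\langle\psi\rangle^{q-2}$, we find
$$
|z|J+I\leq C|zJ+D|\leq C\int a_0^\theta|f||\psi|^{q-1}.
$$
As $\vep\to0$, the left side increases to the finite quantity
$$
E:=|z|\int a_0|\psi|^q+\int_{\{\psi\neq0\}}|\psi|^{q-2}|\nabla\psi|^2.
$$
The Sobolev inequality for $\langle\psi\rangle^{q/2}-\vep^{q/2}$ gives $\|\psi\|_{q\chi}^q\leq CE$. Therefore, for both values of $\theta$,
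$$
E\leq C\|f\|_q\Big(\int a_0^{\theta p}|\psi|^q\Big)^{1/p}\leq C\|f\|_q|z|^{-\theta}E^{1/p},
$$
that is, $E^{1/q}\leq C|z|^{-\theta}\|f\|_q$. Now apply H\"older's inequality to
\begin{align*}
|\nabla\psi|&=\big(|\psi|^{q-2}|\nabla\psi|^2\big)^{1/2}|\psi|^{1-q/2},\\
(1+|z|a_0)^{1/p}|\psi|&=\big((1+|z|a_0)|\psi|^q\big)^{1/p}|\psi|^{2-q}.
\end{align*}
These functions are bounded by $CE^{1/q}$ in $L^{q_1}$ and $L^{q_2}$, respectively, where
$$
\frac1{q_1}=\frac12+\frac{2-q}{2q\chi}\leq1-\frac1{2r},\qquad\frac1{q_2}=\frac1p+\frac{2-q}{q\chi}\leq1-\frac1r.
$$
Since $(2r)'<r'$, this proves the lemma.
\end{proof}

\begin{lem}[Test function]\label{lem:test}
Let $h>0$ and $0\leq f\in L^\infty(B_1)$. There is a nonnegative $\Phi\in C^1((0,\infty);H^2(B_1))$ such that
$$
a_0\Phi_s-\Delta\Phi=h^{-1}e^{-s/h}a_0^\theta f.
$$
Moreover, for every $S>0$ and a universal $C$,
$$
\Big\|\sup_{s\geq S/4}\big(\Phi+|\nabla\Phi|\big)\Big\|_{(2r)'}+\Big\|S\Big(1+\frac{a_0}S\Big)^{1/p}\sup_{s\geq S/4}|\Phi_s|\Big\|_{r'}\leq CS^{\theta-1}\|f\|_q.
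$$
\end{lem}

\begin{proof}
Let $\psi_z=G_z(a_0^\theta f)$, and let $\mathcal R$ consist of the rays $\arg z=\pm\omega$, oriented upward. Define
$$
\Phi(\cdot,s):=\frac1{2\pi i}\int_{\mathcal R}\frac{e^{zs}}{1+zh}\,\psi_z\,dz.
$$
On $\mathcal R$ we have $|e^{zs}|\leq e^{-4\kappa|z|s}$ and $|1+zh|\geq\kappa(1+|z|h)$, with $\kappa>0$ universal. The norm $\|\psi_z\|_{H^2}$ grows at most linearly in $|z|$, so $\Phi$ has the stated regularity. Its equation follows by taking the residue at $z=-1/h$.

By Fubini's theorem and Cauchy's formula in the sector, for $\mu>0$,
$$
\int_0^\infty e^{-\mu s}\Phi\,ds=\frac1{2\pi i}\int_{\mathcal R}\frac{\psi_z\,dz}{(1+zh)(\mu-z)}=\frac{\psi_\mu}{1+\mu h}.
$$
The maximum principle gives $(-\partial_\mu)^j\psi_\mu=j!\,(G_\mu a_0)^j\psi_\mu\geq0$ for all $j\geq0$. So the Laplace transform of $\Phi$ is a product of completely monotone functions. By Bernstein's theorem and uniqueness of the Laplace transform, $\Phi\geq0$.

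For $s\geq S/4$, we have the pointwise bounds
\begin{align*}
\Phi+|\nabla\Phi|&\leq C\int_{\mathcal R}e^{-\kappa|z|S}\big(|\psi_z|+|\nabla\psi_z|\big)|dz|,\\
S|\Phi_s|&\leq C\int_{\mathcal R}e^{-\kappa|z|S}|z|S\,|\psi_z||dz|.
\end{align*}
Also, $|z|S(1+a_0/S)^{1/p}\leq(1+|z|S)(1+|z|a_0)^{1/p}$. By Minkowski's inequality and Lemma~\ref{lem:res}, both norms in the statement are at most
$$
C\|f\|_q\int_0^\infty e^{-\kappa\mu S}(1+\mu S)\mu^{-\theta}\,d\mu=CS^{\theta-1}\|f\|_q.\qedhere
$$
\end{proof}

\section{An $\vep$-regularity theorem}\label{sec:eps}

We keep the notation of Section~\ref{sec:notation}. For $i\geq-1$, let $s_i=2^{-i}$ and $U_i=U(\cdot,s_i)$. Let $J_i(x)$ be the smallest closed interval containing $u(x,t)$ for all $-s_i<t<0$. It contains $u_0(x)$, and its length is at most $U_i(x)$. We measure the error made in freezing the coefficient by
$$
A_i(x):=\max_{\xi\in J_i(x)}|c'(\xi)-a_0(x)|,\qquad Y_i:=\frac{A_i}{s_i}\Big(1+\frac{a_0}{s_i}\Big)^{-1/p}.
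$$

\begin{thm}\label{thm:eps}
There is a universal $\vep_0>0$ with the following property. Suppose that one of these conditions holds:
\begin{enumerate}[$(a)$]
\item $\|U_i\|_{L^1(B_2)}\leq\vep_0s_i^\beta$ for all $i\geq-1$;
\item $\|U_i\|_{L^1(B_2)}+\|A_i\|_{L^\ell(B_2)}\leq Ns_i$ for all $i\geq-1$, where $N<\infty$ and $\frac1\ell+\frac1p<\frac1r$.
\end{enumerate}
Then there is $V\in L^p(B_{1/4})$ such that
$$
\Delta u_0+\dive k(u_0)=Vu_0\quad\text{in }\mathcal D'(B_{1/4}).
$$
\end{thm}

Condition $(b)$ is needed only in Section~\ref{sec:generic}. The proof rests on the next lemma. It bounds the variation at one time scale by weaker norms at the longer scales.

\begin{lem}\label{lem:key}
There is a universal $C$ such that, for $\theta\in\{0,1/p\}$, $0<\rho<\rho'\leq1$, and $j\geq1$,
$$
\|a_0^\theta U_j\|_{L^p(B_\rho)}\leq\frac{Cs_j}{(\rho'-\rho)^2}\sum_{i=0}^{j-1}s_i^{\theta-1}\Big(\|U_i\|_{L^{2r}(B_{\rho'})}+\|Y_iU_i\|_{L^r(B_{\rho'})}\Big).
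$$
\end{lem}

\begin{proof}
Let $h=s_j$, let $f\geq0$ be bounded with $\|f\|_q\leq1$, and take $\Phi$ from Lemma~\ref{lem:test}. Let $\eta(x)$ be a cut-off between $B_\rho$ and $B_{\rho'}$. Let $\zeta(s)$ be a cut-off equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. For $\varphi=\eta\zeta\Phi(\cdot,s+h)$, we have
\begin{align*}
a^\vep\varphi_s-\Delta\varphi={}&\eta\zeta h^{-1}e^{-1-s/h}a_0^\theta f+(a^\vep-a_0)\eta\zeta\Phi_s\\
&+a^\vep\eta\zeta'\Phi-\zeta(2\nabla\eta\cdot\nabla\Phi+\Phi\Delta\eta),
\end{align*}
where $\Phi$ and its derivatives are evaluated at $s+h$. Hence \eqref{eq:sub} gives
\begin{multline*}
\frac1h\int_{B_\rho}a_0^\theta f\int_0^hw^\vep\,dsdx\\
\leq\frac C{(\rho'-\rho)^2}\int_{B_{\rho'}}\int_0^{3/4}w^\vep\big(\Phi+|\nabla\Phi|+|a^\vep-a_0||\Phi_s|\big)\,dsdx.
\end{multline*}
Split $(0,3/4)$ into the intervals $I_i=[\frac38s_i,\frac34s_i)$ for $0\leq i\leq j-2$, and $I_{j-1}=(0,\frac34s_{j-1})$. Let $\vep<h/4$. On $I_i$ we have $s+h\geq s_i/4$ and $|a^\vep-a_0|\leq A_i$, and moreover $\int_{I_i}w^\vep\,ds\leq U_i$. By H\"older's inequality and Lemma~\ref{lem:test} with $S=s_i$, the integral over $B_{\rho'}\times I_i$ is at most
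$$
Cs_i^{\theta-1}\Big(\|U_i\|_{L^{2r}(B_{\rho'})}+\|Y_iU_i\|_{L^r(B_{\rho'})}\Big).
$$
To conclude, let $\vep\to0$ using \eqref{eq:wU} and Fatou's lemma, and take the supremum over $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eps}]
We first show that $U_j$ decays in $L^p$ at a rate slightly below the Lipschitz one. We then recover the Lipschitz rate at the price of a small power of $a_0$.\medskip

\noindent\textbf{Step 1.} \textit{The freezing error.} For $\xi\in J_i(x)$, we have $|c'(\xi)^\sigma-a_0^\sigma|\leq LU_i$. Since $1-\sigma=1/p$, it follows that
$$
A_i\leq C\big(a_0^{1/p}U_i+U_i^{1/\sigma}\big).
$$
As $1\leq1/\sigma\leq2$, we obtain
\begin{equation}\label{eq:Y}
Y_i\leq C\big(s_i^{-\sigma}U_i+(s_i^{-\sigma}U_i)^{1/\sigma}\big)\leq C\big(1+s_i^{-2\sigma}U_i^2\big).
\end{equation}

\noindent\textbf{Step 2.} \textit{Iteration on shrinking balls.} Let $\tilde r=2r$ in case $(a)$, and $\tilde r=\max\{2r,(\frac1r-\frac1\ell)^{-1}\}$ in case $(b)$. Then $1<\tilde r<p$, so $\frac1{\tilde r}=\vartheta+\frac{1-\vartheta}p$ for some $\vartheta\in(0,1)$. Set
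$$
\nu=\vartheta\delta,\qquad\rho_j=\tfrac12\big(1+s_j^{\nu/2}\big).
$$
Note that $\rho_0=1$, $(\rho_{j-1}-\rho_j)^{-2}\leq Cs_j^{-\nu}$, and $\tau+\nu<1$. In case $(b)$, constants may also depend on $\ell$ and $N$. We claim that, for a suitable $K$,
\begin{equation}\label{eq:claim}
\|U_j\|_{L^p(B_{\rho_j})}\leq Ks_j^\tau\quad\text{for all }j\geq0.
\end{equation}

Suppose that this holds for all indices $i<j$, and write
$$
R_i:=\|U_i\|_{L^{2r}(B_{\rho_i})}+\|Y_iU_i\|_{L^r(B_{\rho_i})}.
$$
In case $(a)$, we use \eqref{eq:Y}, $3r\leq p$, and interpolation between $L^1$ and $L^p$:
\begin{align*}
R_i&\leq C\|U_i\|_{L^{\tilde r}(B_{\rho_i})}+Cs_i^{-2\sigma}\|U_i\|^3_{L^p(B_{\rho_i})}\\
&\leq C(\vep_0s_i^\beta)^\vartheta(Ks_i^\tau)^{1-\vartheta}+CK^3s_i^{\tau+2\delta}\leq CK_*s_i^{\tau+\nu},
\end{align*}
where $K_*:=\vep_0^\vartheta K^{1-\vartheta}+K^3$. In case $(b)$, we have $\|Y_i\|_{L^\ell}\leq N$, so $R_i\leq C\|U_i\|_{L^{\tilde r}(B_{\rho_i})}$. The same bound then holds with $K_*:=K^{1-\vartheta}$. In both cases, Lemma~\ref{lem:key} with $\theta=0$, $\rho=\rho_j$, and $\rho'=\rho_{j-1}$ gives
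$$
\|U_j\|_{L^p(B_{\rho_j})}\leq CK_*s_j^{1-\nu}\sum_{i<j}s_i^{\tau+\nu-1}\leq CK_*s_j^\tau.
$$
The induction closes if $CK_*\leq K$. By Lemma~\ref{lem:bounded}, it starts if $C\|U_{-1}\|_{L^1(B_2)}\leq K$. In case $(a)$, both conditions hold if we choose first $K$ and then $\vep_0$ small and universal. In case $(b)$, they hold for $K$ large. This proves \eqref{eq:claim}, together with $R_i\leq Cs_i^\tau$ for all $i$.\medskip

\noindent\textbf{Step 3.} \textit{The Lipschitz rate.} Apply Lemma~\ref{lem:key} with $\theta=1/p$, $\rho=1/4$, and $\rho'=1/2$. Since $\frac1p-1+\tau=\delta$,
\begin{equation}\label{eq:lip}
\|a_0^{1/p}U_j\|_{L^p(B_{1/4})}\leq Cs_j\sum_{i\geq0}s_i^\delta\leq Cs_j.
\end{equation}

\noindent\textbf{Step 4.} \textit{The equation at time zero.} Let $h=s_j/2$. Integrating \eqref{eq:main} in time,
$$
\frac{c(u_0)-c(u(\cdot,-h))}h=\fint_{-h}^0\big(\Delta u+\dive k(u)\big)\,dt.
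$$
The right side tends to $\Delta u_0+\dive k(u_0)$ in distributions as $j\to\infty$. The left side equals
$$
a_0\,\frac{u_0-u(\cdot,-h)}h+O\Big(\frac{U_j^2}{s_j}\Big).
$$
The last term tends to zero in $L^1(B_{1/4})$ by \eqref{eq:claim}, because $2\tau>1$. Since $c'(0)=0$, we have $a_0=a_0^\sigma a_0^{1/p}\leq L|u_0|a_0^{1/p}$. So the first term has the form $V_ju_0$, with $|V_j|\leq2La_0^{1/p}U_j/s_j$. By \eqref{eq:lip}, a subsequence of $V_j$ converges weakly in $L^p(B_{1/4})$, and its limit is the required $V$.
\end{proof}

\section{Regularity of the free boundary}\label{sec:fb}

\subsection{The size of the singular set}
We use the following known facts. Part $(i)$ is the strong unique continuation property \cite{GL}. Part $(ii)$ is due to Hardt and Simon \cite{HS} for the nodal set, and to Naber and Valtorta \cite[Theorem~1.1]{NV} for the critical set.

\begin{thm}\label{thm:elliptic}
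Let $w\in W^{2,p}(B)$, $p>n$, solve $\Delta w+b\cdot\nabla w=0$ in a ball $B$, with $b$ bounded. If $w\not\equiv0$, then:
\begin{enumerate}[$(i)$]
\item $w$ has no zero of infinite order;
\item $\{w=0\}$ has locally finite $\h^{n-1}$ measure, and $\{w=|\nabla w|=0\}$ has locally finite $\h^{n-2}$ measure.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $r=n$, and take $p$ as in \eqref{eq:p} with $1-n/p\geq\alpha$. By $(H_3)$ and the differentiability of monotone functions,
$$
\Theta(t):=\sup_{0<s<t}\frac1s\,|\partial_tu|\big(\Omega\times(t-s,t)\big)<\infty\quad\text{for a.e. }t.
$$
Fix such a time, and let $v=u(\cdot,t)$. Let $\B_t$ be the set of points of $\Omega$ that have no neighborhood in which
\begin{equation}\label{eq:v}
\Delta v+\dive k(v)=Vv\quad\text{for some }V\in L^p.
\end{equation}
This set is closed in $\Omega$.\medskip

\noindent\textbf{Step 1.} \textit{The measure of $\B_t$.} Let $E\subset\B_t$ be compact, and let $R\in(0,1)$ be small. For $x_0\in E$, the function $u(x_0+R\,\cdot,t+R^2\,\cdot)$ solves \eqref{eq:main} in $B_2\times(-2,0)$ with $Rk$ in place of $k$. The constant $L$ is unchanged, and condition $(a)$ of Theorem~\ref{thm:eps} must fail. Hence, for some $i\geq-1$,
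\begin{equation}\label{eq:bad}
|\partial_tu|\big(B_{2R}(x_0)\times(t-R^2s_i,t)\big)>\vep_0R^ns_i^\beta.
\end{equation}
Take a maximal family of disjoint balls $B_{2R}(x_0)$ with centers in $E$. For a given $i$, at most $\Theta(t)R^2s_i/(\vep_0R^ns_i^\beta)$ of them satisfy \eqref{eq:bad}. Since $\beta<1$, summing in $i$ shows that the family has at most $C\Theta(t)R^{2-n}$ members. The doubled balls cover $E$. Letting $R\to0$ and exhausting $\B_t$, we get
$$
\h^{n-2}(\B_t)\leq C\Theta(t).
$$
In particular $\h^{n-1}(\B_t)=0$, so $\Omega\setminus\B_t$ is connected.\medskip

\noindent\textbf{Step 2.} \textit{Local structure.} Let $x_0\in\Omega\setminus\B_t$. Since $v$ and $k(v)$ are bounded, \eqref{eq:v} gives $v\in W^{1,p}$ near $x_0$. Then $\dive k(v)=b\cdot\nabla v$ with $b$ bounded, and so $v\in W^{2,p}\subset C^{1,\alpha}$ near $x_0$.

On a small ball $B=B_R(x_0)$, solve $\Delta\phi+b\cdot\nabla\phi=V\phi$ with $\phi=1$ on $\partial B$. After rescaling to the unit ball, the drift is $O(R)$ in $L^\infty$ and the potential is $O(R^{2-n/p})$ in $L^p$. For small $R$, there is therefore a solution $\phi\in W^{2,p}(B)$ with $|\phi-1|\leq1/2$. The quotient $w=v/\phi$ satisfies
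\begin{equation}\label{eq:quot}
\Delta w+\big(b+2\nabla\phi/\phi\big)\cdot\nabla w=0\quad\text{in }B.
\end{equation}
It has the same zeros as $v$, with the same orders of vanishing.\medskip

\noindent\textbf{Step 3.} \textit{Conclusion.} By Theorem~\ref{thm:elliptic}$(i)$, the set of points near which $v$ vanishes identically is both open and closed in $\Omega\setminus\B_t$. So either $v\equiv0$, or $w\not\equiv0$ in every ball from Step~2. In the second case, Theorem~\ref{thm:elliptic} and the implicit function theorem give $(ii)$ and $(iii)$. If $k=0$, the drift in \eqref{eq:quot} is $C^{0,\alpha}$. Then $w\in C^{2,\alpha}_{\loc}(B)$ by Schauder theory, and the regular part of the free boundary is $C^{2,\alpha}$.
\end{proof}

\begin{rem}
Let $\beta<\gamma<1$, and replace $1/s$ by $s^{-\gamma}$ in the definition of $\Theta(t)$. The new quantity is finite for $\h^\gamma$-a.e.~$t$. At such times, Step~1 gives $\h^{n-2\gamma}(\B_t)<\infty$, and the remaining steps are unchanged. Hence the times at which $u(\cdot,t)\not\equiv0$ has a zero set of positive volume form a set of Hausdorff dimension at most $\beta<1$.
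\end{rem}

\subsection{Optimality}
The alternative $u(\cdot,t)\equiv0$ cannot be omitted. Indeed, if $c$ vanishes on $(-\infty,0]$, then every bounded nonpositive function of $t$ alone is a solution. Two more examples concern the dimension bound and the range of exponents.

\begin{thm}\label{thm:optimal}
\begin{enumerate}[$(i)$]
\item If $k=0$, there is a solution with $\dim_\h\Sigma_t=n-2$ for all $t$.
\item For the laws \eqref{eq:vG} with $1<m<2$, there is a stationary solution $u\not\equiv0$ in a ball whose zero set is a half-ball.
\end{enumerate}
\end{thm}

\begin{proof}
For $(i)$, take $u=x_1x_2$. For $(ii)$, note that $k(y)=k_n(y)e_n$ with $k_n(y)/y^{m-1}\to2$ as $y\to0^+$. Since $m<2$, the function $1/k_n$ is integrable at $0$. Near the origin, set $u=0$ for $x_n\geq0$, and define $u>0$ for $x_n<0$ by
$$
\int_0^{u}\frac{dy}{k_n(y)}=-x_n.
$$
Then $u\in C^1$ and $\nabla u+k(u)=0$, so $u$ solves \eqref{eq:main}.
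\end{proof}

The singular behavior of \eqref{eq:vG} for $m<2$ is familiar in hydrology \cite{IVB}. The example in $(ii)$ relies on gravity, and it does not decide what happens for $k=0$ and $m\leq2$.

\section{Generic regularity}\label{sec:generic}

We now work in the setting of Theorem~\ref{thm:generic}. Fix $\Lambda>0$ and $0<t_1<T/2$, and let $Q'=\Omega\times(2t_1,T)$. Since $n\leq3$ and $m>2$, we can choose
$$
\frac n2<r<\ell<\min\Big\{2,\frac{m+1}2\Big\}.
$$
Let $p$ satisfy \eqref{eq:p} and $\frac1\ell+\frac1p<\frac1r$. We need two lemmas.

\begin{lem}[Estimates for the family]\label{lem:family}
There are $K,\kappa>0$ such that, for $-\Lambda\leq\lambda\leq\lambda'\leq\Lambda$,
\begin{equation}\label{eq:family}
\partial_tu^\lambda\leq K\quad\text{and}\quad u^{\lambda'}-u^\lambda\geq\kappa(\lambda'-\lambda)\quad\text{in }Q'.
\end{equation}
Moreover, $\partial_tc'(u^\lambda)\in L^\ell(Q')$ for a.e.~$\lambda\in(-\Lambda,\Lambda)$.
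\end{lem}

\begin{proof}
Let $c_j(y)=(c*\varrho_j)(y)+e^y/j$, where $\varrho_j$ is an even mollifier at scale $1/j$. Let $u_j=u_j^\lambda$ solve $\partial_tc_j(u_j)=\Delta u_j$ with lateral data $g+\lambda$ and initial data
$$
\eta_j\tilde u_j+(1-\eta_j)(g(\cdot,0)+\lambda).
$$
Here $\tilde u_j$ are mollifications of $v_0^{1/m}$, and $\eta_j\in C_c^\infty(\Omega)$ are cut-offs increasing to $1$. These solutions are smooth for $t>0$, uniformly bounded, and nondecreasing in $\lambda$. Testing with $u_j-g-\lambda$ bounds them in $L^2(0,T;H^1(\Omega))$. On their range,
$$
c'\leq c_j'\leq Mc_j''\leq C,
$$
where the first inequality uses the convexity of $c'$. All constants below are independent of $j$ and $\lambda$.\medskip

\noindent\textbf{Step 1.} \textit{The one-sided bound.} This is an estimate of Aronson--B\'enilan type \cite{AB}. The function $w=\partial_tu_j$ solves
$$
c_j'(u_j)w_t+c_j''(u_j)w^2=\Delta w,
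$$
and it equals $g_t$ on the lateral boundary. For $t>t_1/2$, the function $\|g_t\|_\infty+M/(t-t_1/2)$ is a supersolution. Hence $\partial_tu_j\leq K$ for $t\geq t_1$, with $K>0$.

Since $t_1$ is arbitrary, the $u_j$ are bounded in $BV_{\loc}(Q)$, and thus precompact in $L^1(Q)$. Every limit solves \eqref{eq:main}, has trace $g+\lambda$, and takes the datum $v_0$ in the sense of distributions. Two such solutions $u,v$ coincide, as one sees by testing the difference of their equations on $(0,T')$ with $\int_t^{T'}(u-v)$, for each $T'<T$. So $u_j^\lambda\to u^\lambda$ in $L^1(Q)$.\medskip

\noindent\textbf{Step 2.} \textit{Separation.} For $t\geq t_1$, the difference $z=u_j^{\lambda'}-u_j^\lambda\geq0$ satisfies
$$
c_j'(u_j^{\lambda'})z_t-\Delta z=-\big(c_j'(u_j^{\lambda'})-c_j'(u_j^\lambda)\big)\partial_tu_j^\lambda\geq-C_1z.
$$
We may assume that $c_j'\leq C_1$. Let $\Psi$ solve $C_1\Psi_t-\Delta\Psi+C_1\Psi=0$ in $\Omega\times(t_1,T]$, with $\Psi=(t-t_1)/T$ on the parabolic boundary. Then $\Psi_t\geq0$, and $\Psi\geq\kappa>0$ on $\overline{Q'}$. By the maximum principle, $z\geq(\lambda'-\lambda)\Psi$. Thus \eqref{eq:family} holds for the $u_j^\lambda$, and it passes to the limit.\medskip

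\noindent\textbf{Step 3.} \textit{Averaging in $\lambda$.} Testing the equation with $(t-t_1)^+\partial_t(u_j-g)$ gives
\begin{equation}\label{eq:energy}
\iint_{Q'}(u_j^+)^{m-1}|\partial_tu_j|^2\leq C.
\end{equation}
Let $\gamma=(m-1-\ell)/(2-\ell)$, and let $F(y)=y^\gamma$ for $y>0$ and $F(y)=0$ otherwise. Our choice of $\ell$ means that $\gamma>-1$, so $F$ is locally integrable. By Step~1, $|\partial_tu_j|\leq2K-\partial_tu_j$ in $Q'$. Hence, for each $x$,
$$
\int_{2t_1}^TF(u_j)|\partial_tu_j|\,dt\leq2K\int_{2t_1}^TF(u_j)\,dt+C.
$$
By Step~2, $\int_{-\Lambda}^\Lambda F(u_j^\lambda(x,t))\,d\lambda\leq C/\kappa$ at each point of $Q'$. Therefore,
\begin{equation}\label{eq:average}
\int_{-\Lambda}^\Lambda\iint_{Q'}F(u_j^\lambda)|\partial_tu_j^\lambda|\,dxdt\,d\lambda\leq C.
\end{equation}
Finally,
$$
|\partial_tc'(u_j)|^\ell=C\big((u_j^+)^{m-1}|\partial_tu_j|^2\big)^{\ell-1}\big(F(u_j)|\partial_tu_j|\big)^{2-\ell}.
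$$
By H\"older's inequality, \eqref{eq:energy}, and \eqref{eq:average}, its integral over $(-\Lambda,\Lambda)\times Q'$ is bounded. Fatou's lemma gives $\liminf_j\|\partial_tc'(u_j^\lambda)\|_{L^\ell(Q')}<\infty$ for a.e.~$\lambda$, which proves the last claim.
\end{proof}

For a ball $B\subset\Omega$ and $N>0$, let $\mathcal C(B,N)$ be the set of functions $v$ on $B$ such that
$$
\Delta v=Vv\quad\text{with}\quad\|v\|_{L^\infty(B)}+\|V\|_{L^p(B)}\leq N,
$$
and such that $v=|\nabla v|=0$ at some point of the closed concentric ball of half the radius. By the interior $W^{2,p}$ estimates, $\mathcal C(B,N)$ is closed in $L^1(B)$.

\begin{lem}[Sard property]\label{lem:sard}
Let $n\leq3$ and $E\subset\R$. Suppose that $v_\lambda\in\mathcal C(B,N)$ for $\lambda\in E$, and that $v_{\lambda'}-v_\lambda\geq\kappa(\lambda'-\lambda)$ whenever $\lambda<\lambda'$ are in $E$. Then $E$ has measure zero.
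\end{lem}

\begin{proof}
For $\lambda\in E$, choose a critical zero $x_\lambda$ of $v_\lambda$ in the half ball. Since $v_\lambda\in C^{1,1-n/p}_{\loc}$, we have $|v_\lambda|\leq C|x-x_\lambda|^{2-n/p}$. As $p\geq4n$, for small $R$ this gives
\begin{equation}\label{eq:lap}
\Big(\fint_{B_R(x_\lambda)}|\Delta v_\lambda|^p\Big)^{1/p}\leq CR^{2-2n/p}\leq CR^{3/2}.
\end{equation}
Fix $\lambda$, write $v=v_\lambda$, and place $x_\lambda$ at the origin. By the pointwise estimates of Calder\'on and Zygmund \cite{CZ}, \eqref{eq:lap} implies that there are homogeneous polynomials $P_2,P_3$ of degrees $2,3$ with
\begin{equation}\label{eq:taylor}
|v-P_2-P_3|+|x|\,|\nabla(v-P_2-P_3)|\leq C|x|^{7/2}\quad\text{near }0.
\end{equation}

Let $\lambda'\in E$, and put $y=x_{\lambda'}$, $\rho=|y|$, and $d=|v(y)|$. We claim that $d\leq C_\lambda\rho^{7/2}$, with $C_\lambda$ independent of $\lambda'$. It suffices to consider small $\rho>0$. The function $D=|v_{\lambda'}-v|$ equals $\pm(v_{\lambda'}-v)$, so $D(y)=d$ and $|\nabla D(y)|=|\nabla v(y)|$. Let $H\geq0$ be its harmonic replacement in $B_{n\rho}(y)$. By \eqref{eq:lap} for $\lambda$ and for $\lambda'$,
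$$
|D-H|+\rho|\nabla(D-H)|\leq C\rho^{7/2}.
$$
A nonnegative harmonic function in this ball satisfies $\rho|\nabla H(y)|\leq H(y)$. Therefore,
\begin{equation}\label{eq:harnack}
\rho|\nabla v(y)|\leq d+C\rho^{7/2}.
\end{equation}
By \eqref{eq:taylor} and Euler's identity,
\begin{align*}
2v(y)-y\cdot\nabla v(y)&=-P_3(y)+O(\rho^{7/2}),\\
3v(y)-y\cdot\nabla v(y)&=P_2(y)+O(\rho^{7/2}).
\end{align*}
The first identity and \eqref{eq:harnack} give $d\leq C\rho^3$. Then $|\nabla v(y)|\leq C\rho^2$, and so $|\nabla P_2(y)|\leq C\rho^2$. Diagonalizing $P_2$, we see that $|P_2|\leq C_\lambda|\nabla P_2|^2$, whence $|P_2(y)|\leq C_\lambda\rho^4$. The second identity and \eqref{eq:harnack} now prove the claim.

Since $d\geq\kappa|\lambda'-\lambda|$, we have shown that
$$
|\lambda'-\lambda|\leq C_\lambda|x_{\lambda'}-x_\lambda|^{7/2}\quad\text{for all }\lambda,\lambda'\in E.
$$
Thus $E$ is a countable union of images of subsets of $\R^n$ under H\"older maps of exponent $7/2$. Hence $\dim_\h E\leq2n/7<1$.
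\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Since $u^\lambda$ is bounded and $\partial_tu^\lambda\leq K$, condition $(H_3)$ holds in $Q'$. By Lemma~\ref{lem:family} and Lebesgue's differentiation theorem, for a.e.~$\lambda\in(-\Lambda,\Lambda)$ and a.e.~$t\in(2t_1,T)$,
$$
|\partial_tu^\lambda|\big(\Omega\times(t-s,t)\big)+\int_{t-s}^t\|\partial_tc'(u^\lambda)\|_{L^\ell(\Omega)}=O(s)\quad\text{as }s\to0.
$$
Rescale around any point $(x_0,t)$ with $x_0\in\Omega$. Because $c'$ is monotone, $A_i(x)$ is at most the variation of $c'(u^\lambda(x,\cdot))$ over the corresponding time interval. By Minkowski's inequality, condition $(b)$ of Theorem~\ref{thm:eps} holds. So $v=u^\lambda(\cdot,t)$ satisfies \eqref{eq:v} near every point of $\Omega$.

It remains to exclude critical zeros. The map $(\lambda,t)\mapsto u^\lambda(\cdot,t)\in L^1(\Omega)$ is monotone in $\lambda$ and left-continuous in $t$, hence Borel. So the set
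$$
\big\{(\lambda,t)\in(-\Lambda,\Lambda)\times(2t_1,T):u^\lambda(\cdot,t)|_B\in\mathcal C(B,N)\big\}
$$
is Borel. By \eqref{eq:family} and Lemma~\ref{lem:sard}, its section at each fixed $t$ is null. By Fubini's theorem, the set itself is null. Taking the union over rational balls $B$ and integers $N$, we conclude that $u^\lambda(\cdot,t)$ has no critical zero for a.e.~$\lambda$ and a.e.~$t$. The $C^{2,\alpha}$ regularity follows from \eqref{eq:quot}, as $p$ may be taken arbitrarily large. Finally, let $\Lambda\to\infty$ and $t_1\to0$ along sequences.
\end{proof}

\end{document}
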